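\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{remark}[theorem]{\sc Remark}
\def\div{\operatorname{div}}
\def\Def{\operatorname{Def}}
\def\tr{\operatorname{tr}}
\def\L{{\mathcal L}}
\def\T{{\mathcal T}}
\def\G{{\mathcal G}}
\def\N{{\mathcal N}}
\def\B{{\mathcal B}}
\def\K{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cW{{\mathcal W}}
\def\cI{{\mathcal I}}
\def\bA{{\mathbb A}}
\def\bj{{\mathbf j}}
\def\ls{\lesssim}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Navier-Stokes and a Koiter shell with inertia]
{Navier-Stokes equations coupled to a nonlinear Koiter shell with inertia in three dimensions}
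\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A viscous incompressible fluid in dimension two or three is enclosed by an undamped nonlinear Koiter shell that moves both normally and tangentially. For every thickness and every shell density $\rho\ge0$, we determine exactly which initial velocities in $H^2$ give rise to a local strong solution, and we prove uniqueness in the class where existence holds. Small solutions are global. They come to rest exponentially fast if the linear and angular momenta vanish.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem statement and background}
In the interaction of a viscous fluid with an elastic solid, the fluid is parabolic while the solid dissipates nothing. Coutand and Shkoller \cite{CoSh} showed how to construct strong solutions despite this mismatch when the solid is a bulk body. When the solid is a thin shell forming the boundary of the fluid, there is a second difficulty. The bending energy controls second derivatives only in the direction of the normal, and the normal is an unknown.

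Cheng, Coutand and Shkoller \cite{CCS} treated a two-dimensional fluid enclosed by a nonlinear Koiter shell without inertia. Their theorem gives a local solution for initial velocities in $H^2$, and uniqueness in a smoother class for velocities in $H^4$. A biofluid shell is studied in \cite{CCS2}. Cheng and Shkoller \cite{CS} proved local existence and uniqueness for the Koiter shell with inertia in two dimensions, and without inertia in three. The restriction on inertia in three dimensions is noted in \cite{LR,BMSS}.

Most later work restricts the displacement to a fixed direction, so that it becomes a scalar. In that setting weak solutions are known for linear \cite{LR} and nonlinear \cite{MS} Koiter shells. Strong solutions for undamped linear beams are obtained in \cite{BT,SS,Liu}. Breit, Mensah, Schwarzacher and Su \cite{BMSS} recently constructed local strong solutions for an undamped linear shell with inertia in three dimensions, again with scalar displacement. A priori decay estimates for a fluid-plate model appear in \cite{BKLM}, and weak solutions with unrestricted displacement in the plane appear in \cite{KSS}. As far as we know, local existence for the full Koiter model with inertia in three dimensions has remained open, as has global existence for small data.

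Let $\Omega\subset{\mathbb R}^d$, $d\in\{2,3\}$, be a bounded domain with smooth connected boundary $\Gamma$. We seek embeddings $\eta(t)$ of $\overline\Omega$, and a velocity $u$ and pressure $p$ on $\Omega(t)=\eta(t,\Omega)$, such that
\begin{subequations}\label{euler}
\begin{alignat}{2}
u_t+\nabla_uu-\nu\Delta u+\nabla p&=f,\qquad \div u=0&\quad&\text{in }\Omega(t),\\
\eta_t&=u\circ\eta&&\text{in }\Omega,\\
\rho X_{tt}+\L(X)&=-\sqrt{\tfrac{\det g}{\det g_0}}\,\big[(\nu\Def u-pI)\circ X\big]n&&\text{on }\Gamma,\\
u(0)=u_0,\qquad \eta(0)&=\mathrm{Id}.
\end{alignat}
\end{subequations}
Here $\nu>0$, $\Def u=\nabla u+\nabla u^T$, $X=\eta|_\Gamma$, and $\rho\ge0$ is the mass of the shell per unit reference area. The outer unit normal and the two fundamental forms of $X$ are $n$, $g$ and $b$; those of $\Gamma$ are $N$, $g_0$ and $b_0$. The traction $\L$ is the $L^2(\Gamma)$-gradient of the energy
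\[
E(X)=\frac12\int_\Gamma\big(\bA_mG:G+\bA_bB:B\big),\qquad G=g-g_0,\quad B=b-b_0 .
\]
For a Koiter shell of thickness $\varepsilon$, the tensors $\bA_m$ and $\bA_b$ are fixed multiples of $\varepsilon$ and $\varepsilon^3$ times the elasticity tensor \cite{Ci}. We assume only that they are smooth, symmetric and positive definite on symmetric tensors. In particular, no relation among thickness, curvature and viscosity is imposed. The problem of \cite{CCS} is the case $d=2$, $\rho=0$.

\subsection{Outline of the argument}
As in \cite{CCS,SS,BMSS}, we first differentiate in time. Differentiating also along $\Gamma$ would produce commutators that are as strong as the viscous dissipation and are not small. We avoid them in three steps. A good unknown, obtained by rotating the Laplacian of the displacement into the reference frame, turns the shell traction into the linear Koiter operator plus a small error. A Schur complement then removes the normal displacement from the tangential equation. Finally, the normal velocity is recovered from the time-differentiated estimate by interpolation. We also test with fractional derivatives of the displacement to transfer dissipation from the fluid to the shell, an idea used in \cite{MS}.

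\section{Formulation of the problem}
\subsection{Geometric identities}
We write $x$ for the identity map and $w=X-x$. The Levi-Civita derivative and Laplacian of $g_0$ are $D$ and $\Delta_\Gamma$. They act on each Cartesian component of an ${\mathbb R}^d$-valued map. Thus $g_{\alpha\beta}=D_\alpha X\cdot D_\beta X$, $b=n\cdot D^2X$, and
\begin{equation}\label{GW}
\begin{gathered}
D^2_{\alpha\beta}X=\Theta^\sigma_{\alpha\beta}D_\sigma X+b_{\alpha\beta}n,\qquad
D_\alpha n=-b_{\alpha\sigma}g^{\sigma\tau}D_\tau X,\\
\Theta^\sigma_{\alpha\beta}=\tfrac12g^{\sigma\tau}(D_\alpha G_{\beta\tau}+D_\beta G_{\alpha\tau}-D_\tau G_{\alpha\beta}).
\end{gathered}
\end{equation}
The variations of $g$ and $b$ in the direction $\phi$ are
\[
(\gamma_X\phi)_{\alpha\beta}=D_\alpha X\cdot D_\beta\phi+D_\beta X\cdot D_\alpha\phi,\qquad
\beta_X\phi=n\cdot(D^2\phi-\Theta^\sigma D_\sigma\phi).
\]
For $X=x$ we write $\gamma_0$ and $\beta_0=N\cdot D^2$.

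\subsection{The shell traction}
Put $S=\bA_mG$ and $M=\bA_bB$. Then
\[
\la\L(X),\phi\ra=\int_\Gamma\big(S:\gamma_X\phi+M:\beta_X\phi\big).
\]
Let $T^{\sigma\beta}=2S^{\sigma\beta}+M^{\sigma\alpha}b_{\alpha\tau}g^{\tau\beta}$ and $P^\sigma=D_\alpha M^{\alpha\sigma}+M^{\alpha\beta}\Theta^\sigma_{\alpha\beta}$. Integration by parts and \eqref{GW} give
\begin{equation}\label{traction}
\L(X)=-\big(D_\sigma T^{\sigma\beta}+T^{\sigma\alpha}\Theta^\beta_{\sigma\alpha}+P^\sigma b_{\sigma\tau}g^{\tau\beta}\big)D_\beta X+\big(D_\sigma P^\sigma-T:b\big)n .
\end{equation}
The linearization at $X=x$ is $A=\gamma_0^*\bA_m\gamma_0+\beta_0^*\bA_b\beta_0$.

\subsection{Lagrangian formulation}
Set $v=u\circ\eta$, $q=p\circ\eta$, $a=(\nabla\eta)^{-1}$, $J=\det\nabla\eta$, and
\[
\Def_av=\nabla v\,a+(\nabla v\,a)^T,\quad \div_av=\tr(\nabla v\,a),\quad \T(v,q)=J(\nu\Def_av-qI)a^T .
\]
As in the main theorem of \cite{CCS}, the force $F=f\circ\eta$ is prescribed in the material frame. The problem becomes
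\begin{subequations}\label{lag}
\begin{alignat}{2}
\eta_t=v,\qquad Jv_t-\div\T(v,q)&=JF,\qquad\div_av=0&\quad&\text{in }\Omega,\\
\rho v_t+\T(v,q)N+\L(X)&=0&&\text{on }\Gamma,\label{bc}\\
v(0)=u_0,\qquad\eta(0)&=\eta_0 .
\end{alignat}
\end{subequations}
In the theorems $\eta_0=x$; other values are needed to restart the solution. In all cases $J$ is independent of $t$.

\section{Notation and conventions}
The norms of $H^s(\Omega)$, $H^s(\Gamma)$ and $L^\infty(\Gamma)$ are $\|\cdot\|_s$, $|\cdot|_s$ and $|\cdot|_\infty$, and $\la\cdot,\cdot\ra$ is the $L^2(\Gamma)$ pairing. We set
\[
(y,\phi)_H=\int_\Omega Jy\cdot\phi+\rho\la y,\phi\ra,\qquad \|F\|_*^2=\int_0^1\big(\|F\|_1^2+\|F_t\|_0^2\big)dt .
\]
A field on $\Gamma$ splits as $\xi=\xi_T+\xi_NN$, and $[\xi]_s=|\xi_T|_{s+1}+|\xi_N|_{s+2}$. Let $L=\Lambda^2$ be the identity plus the nonnegative connection Laplacian of $T\Gamma\oplus{\mathbb R}N$. It preserves the splitting and differs from $-\Delta_\Gamma$ by a first-order operator. For ${\mathbb R}^d$-valued fields we take $|\xi|_s=|\Lambda^s\xi|_0$.

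A \emph{strong solution} on $[0,T]$ is a solution of \eqref{lag} for which every $\eta(t)$ is an embedding and
\[
\begin{gathered}
v\in{\mathcal V}^3(T):=L^2(0,T;H^3(\Omega))\cap H^1(0,T;H^1(\Omega)),\\
q\in L^2(0,T;H^2(\Omega)),\qquad g,b\in L^2(0,T;H^{5/2}(\Gamma)).
\end{gathered}
\]
This is the existence class of \cite{CCS}. By \eqref{GW}, $w\in L^2H^{7/2}$ and $b_t\in L^2H^{1/2}$. Hence $v$, $w$ and $B$ are continuous in time with values in $H^2(\Omega)$, $H^3(\Gamma)$ and $H^{3/2}(\Gamma)$.

We measure a configuration by
\[
\omega=\|\eta-x\|_3+|B|_{5/4},\qquad\cS=|w|_{7/2}+|B|_{5/2}.
\]
All estimates below assume $\omega\le\omega_0$. The small number $\omega_0$, and the constants in $\ls$, depend only on $\Omega,\nu,\bA_m,\bA_b$ and an upper bound for $\rho$. The constants are independent of $\omega_0$. When $\omega\le\omega_0$, the map $\eta$ is an embedding, and \eqref{GW} gives
\begin{equation}\label{basic}
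\begin{gathered}
\|a-I\|_2+\|J-1\|_2+|w|_{5/2}+|\Theta|_{1/2}+|n-N|_{9/4}\ls\omega,\\
|b_t|_{1/2}+|\Theta_t|_{1/2}+|n_t|_{3/2}\ls|v|_{5/2},\qquad |n_t|_{1/2}\ls|v|_{3/2}.
\end{gathered}
\end{equation}

We use Moser's composition estimate and three standard product rules on $\Gamma$ (see \cite{BCD}). First, $\int f_1f_2f_3$ is bounded on $H^{s_1}\times H^{s_2}\times H^{s_3}$ if $s_i+s_j\ge0$ for $i\ne j$ and $s_1+s_2+s_3\ge1$, provided that equality does not occur in both conditions. Second and third,
\begin{align}
|f_1f_2|_{\pm1/2}&\ls(|f_1|_1+|f_1|_\infty)|f_2|_{\pm1/2},\label{mult}\\
|D^if_1\,D^kf_2|_s&\ls|f_1|_\infty|f_2|_{s+i+k}+|f_2|_\infty|f_1|_{s+i+k}\qquad(s>0).\label{tame}
\end{align}

\section{The main theorems}
\begin{theorem}\label{local}
Let $d\in\{2,3\}$, $\rho\ge0$, $\eta_0=x$ and $\|F\|_*<\infty$. Let $u_0\in H^2(\Omega)$ be divergence free. Then \eqref{lag} has a strong solution on some interval $[0,T]$ if and only if
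\begin{equation}\label{H}
\begin{cases}
u_0|_\Gamma\in H^2(\Gamma)&\text{when }\rho>0,\\
u_0\cdot N\in H^2(\Gamma)\ \text{ and }\ (\Def u_0\,N)_T=0&\text{when }\rho=0.
\end{cases}
\end{equation}
Under \eqref{H}, $T$ can be chosen to depend on the data only through upper bounds for $\|F\|_*$ and
\[
\|u_0\|_{\rm in}:=\|u_0\|_2+|u_0\cdot N|_2+\rho^{1/2}|u_0|_2 ,
\]
where the last term is omitted if $\rho=0$. Any other strong solution with the same data agrees with this one on the part of $[0,T]$ where it is defined.
\end{theorem}

\begin{theorem}\label{global}
There is $\epsilon_*>0$ with the following property. If, in addition to \eqref{H}, $F=0$ and $\|u_0\|_{\rm in}\le\epsilon_*$, then the strong solution exists and is unique for all $t\ge0$. The energy $\cE=\frac12\|v\|_H^2+E(X)$ is nonincreasing, and
\begin{equation}\label{stab}
\|u(t)\|_{H^2(\Omega(t))}\le C,\qquad \|u(t)\|_{H^1(\Omega(t))}+\inf_Q|X(t)-Q|_{5/2}\le C\cE(t)^{1/8},
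\end{equation}
where $Q$ ranges over the rigid motions. Suppose also that $(u_0,r)_H=0$ for every infinitesimal rigid motion $r$. Then $\cE(t)\le Ce^{-ct}\cE(0)$ for some $c>0$, and $X(t)$ converges exponentially in $H^{5/2}(\Gamma)$ to a rigid motion.
\end{theorem}

\begin{remark}
Conditions \eqref{H} are not printed in the theorem of \cite{CCS}, although its proof needs the initial time-differentiated energy to be finite. Theorem \ref{local} shows that they cannot be omitted. In one respect we assume more than \cite{CCS}: our $\Gamma$ is smooth rather than of class $H^{3.5}$. We make no claim about large data for long times.
\end{remark}

\section{Preliminary results}
\subsection{The Stokes problem}
\begin{lemma}\label{stokes}
Let $s\in\{1,2,3\}$. The problem
\[
-\div\T(\phi,\pi)=k,\quad\div_a\phi=f,\quad\phi|_\Gamma=\psi+cx,\quad\int_\Omega\pi=0
\]
has a unique solution $(\phi,\pi,c)$, $c\in{\mathbb R}$, and
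\[
\|\phi\|_s+\|\pi\|_{s-1}\ls\|k\|_{s-2}+\|f\|_{s-1}+|\psi|_{s-1/2}.
\]
For $k=0$ write $\phi=\B(f,\psi)$. Then
\begin{equation}\label{dual}
\begin{gathered}
|c|\ls\|f\|_{L^1}+|\psi|_{-1/2},\qquad\|\B(f,\psi)\|_0\ls\|f\|_{L^{6/5}}+|\psi|_{-1/2},\\
\Big|\int_\Omega Jy\cdot\B(f,\psi)\Big|\ls\|y\|_{3/4}\big(\|f\|_{L^1}+|\psi|_{-1/2}\big).
\end{gathered}
\end{equation}
If $\eta_t=v$, then
\begin{equation}\label{Bt}
\|\partial_t\B(f,\psi)-\B(f_t,\psi_t)\|_1\ls\|v\|_3\big(\|f\|_0+|\psi|_{1/2}\big).
\end{equation}
\end{lemma}
\begin{proof}
For $\eta=x$, existence and the first estimate are classical \cite{Ga}; the constant $c$ restores the flux condition. The general case is a small perturbation, since $H^2(\Omega)$ multiplies $H^{s-1}(\Omega)$. The bound on $c$ follows from $\int_\Omega Jf=\la\psi+cx,Ja^TN\ra$.

Let $(W,\varpi)$ be the solution with data $(Jy,0,0)$. Green's formula gives
\[
\int_\Omega Jy\cdot\B(f,\psi)=-\int_\Omega J\varpi f-\la\T(W,\varpi)N,\psi+cx\ra .
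\]
We have $|\T(W,\varpi)N|_{1/2}+\|\varpi\|_{L^6}\ls\|y\|_0$ and, by interpolation, $\|\varpi\|_{L^\infty}\ls\|\varpi\|_{7/4}\ls\|y\|_{3/4}$. This proves \eqref{dual}, and extends $\B$ to $\psi\in H^{-1/2}$. For \eqref{Bt}, differentiate the equations and use the case $s=1$.
\end{proof}

For $\theta$ on $\Gamma$, let $(W,\pi)$ solve the standard Stokes system in $\Omega$ with $W|_\Gamma=\theta$, constant $\div W$, and $\int\pi=0$. Put $\N\theta=(\nu\Def W-\pi I)N$. The Dirichlet problem for the Stokes system is elliptic, so $\N$ is a pseudodifferential operator of order one (see \cite{Bo,GS}). We have $\la\N\theta,\theta\ra=\frac\nu2\|\Def W\|_0^2$, and $[L,\N]$ has order two. Korn's inequality therefore gives
\begin{equation}\label{DN}
\la\N\theta,L^2\theta\ra\ge c|\theta|_{5/2}^2-C|\theta|_2^2 .
\end{equation}
Suppose that $-\div\T(v,q)=k$ and $\div_av=0$. Apply Lemma \ref{stokes} to $v$, and then, with $\eta=x$, to $v-W$ where $W|_\Gamma=v|_\Gamma$. This gives
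\begin{equation}\label{reduce}
\begin{gathered}
\|v\|_3+\|\nabla q\|_1\ls\|k\|_1+|v|_{5/2},\\
|\T(v,q)N-\N v|_{3/2}\ls\|k\|_1+\|q\|_0+\omega(\|v\|_3+\|q\|_2).
\end{gathered}
\end{equation}

\subsection{The linear shell}
Up to terms of order zero, $\gamma_0\xi$ is twice the symmetrized covariant derivative of $\xi_T$. Also $\beta_0\xi=D^2\xi_N+O(|\xi|+|D\xi_T|)$. Korn's inequality on $\Gamma$ (see \cite{Ci}) yields
\begin{equation}\label{korn}
[\xi]_0^2\ls\la A\xi,\xi\ra+|\xi|_0^2 .
\end{equation}
The blocks $A_{TT}$, $A_{TN}=A_{NT}^*$ and $A_{NN}$ have orders $2$, $3$ and $4$. Since $\Lambda$ has scalar principal symbol, commutation with $\Lambda^s$ gains one order in each block. Hence
\begin{equation}\label{garding}
\la A\xi,\Lambda^{2s}\xi\ra\ge c[\xi]_s^2-C[\xi]_{s-1}^2 .
\end{equation}
Define
\[
\K=(A_{NN}+1)^{-1}A_{NT},\qquad\Sigma=A_{TT}+1-A_{TN}\K .
\]
Then $\K$ has order $-1$, and $\Sigma$ is symmetric of order $2$. Applying \eqref{korn} to $\xi_T-(\K\xi_T)N$ shows that
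\begin{equation}\label{schur}
\la\Sigma\xi_T,\xi_T\ra\ge c|\xi_T|_1^2,\qquad (A\xi+\xi)_T-\K^*(A\xi+\xi)_N=\Sigma\xi_T .
\end{equation}

\subsection{A good unknown}
The rotation
\[
R=I-\frac{(n+N)\otimes(n+N)}{1+n\cdot N}+2N\otimes n
\]
takes $n$ to $N$. We set $\G=L^{-1}RL$.

\begin{lemma}\label{good}
For $0\le s\le4$,
\begin{equation}\label{G}
\begin{gathered}
|(\G-I)\phi|_s\ls\omega|\phi|_s,\qquad|(\G-R)\phi|_{3/2}\ls\omega|\phi|_{1/2},\\
|\G_t\phi|_{5/2}\ls|v|_{5/2}|\phi|_{5/2},\qquad|\G_t\phi|_{3/2}\ls|v|_{3/2}|\phi|_2 .
\end{gathered}
\end{equation}
If $\cS<\infty$ and $\xi=\G w$, then $[\xi]_1\ls\omega$, $\cS\ls[\xi]_{5/2}\ls\cS$, and
\begin{equation}\label{linearize}
R\L(X)=A\xi+r,\qquad|r_T|_{3/2}+|r_N|_{1/2}\ls\omega\cS .
\end{equation}
\end{lemma}
\begin{proof}
We have $|R-I|_{9/4}\ls\omega$, $R_t=O(Dv)$ and $\G-R=-L^{-1}[L,R]$. The product rules give \eqref{G}.

Let $\bj=(w,Dw,B)$, so that $|\bj|_{5/4}\ls\omega$ and $|\bj|_{5/2}\ls\cS$. The quantities $G$, $n-N$, $R-I$ and $n\cdot Lw$ are smooth functions of $(x,\bj)$ that vanish at $\bj=0$. By \eqref{GW}, so is $DR$. Write $\mathcal Q_j$, $j=0,1,2$, for any finite sum of terms $\Psi(x,\bj)D^i\bj\,D^k\bj$ with $\Psi$ smooth and $i+k\le j$. By \eqref{tame},
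\[
|\mathcal Q_j|_{5/2-j}\ls\omega\cS .
\]
Since $L\xi_N=n\cdot Lw$, we obtain $[\xi]_1\ls\omega$ and $[\xi]_{5/2}\ls\cS$. Since $L(\xi-w)=(R-I)Lw=\mathcal Q_1$ and $G=\gamma_0w+\mathcal Q_0$,
\begin{equation}\label{Gxi}
|\xi-w|_{7/2}+|G-\gamma_0\xi|_{5/2}\ls\omega\cS .
\end{equation}

Next, $B=n\cdot D^2w-\frac12|n-N|^2b_0$, so
\[
B-\beta_0\xi=N\cdot(RD^2w-D^2\xi)+\mathcal Q_0 .
\]
From $L\xi=RLw$ and \eqref{Gxi} we have $\Delta_\Gamma\xi=R\Delta_\Gamma w+r_1$ with $|r_1|_{5/2}\ls\omega\cS$. Therefore
\begin{align*}
\Delta_\Gamma(RD^2w-D^2\xi)={}&[\Delta_\Gamma,R]D^2w+[R,D^2]\Delta_\Gamma w+(R-I)[\Delta_\Gamma,D^2]w\\
&+[\Delta_\Gamma,D^2](w-\xi)-D^2r_1 .
\end{align*}
The first three terms are $\mathcal Q_2$, and $[\Delta_\Gamma,D^2]$ has order at most three. Thus the right side is $O(\omega\cS)$ in $H^{1/2}$. Also $|RD^2w-D^2\xi|_0\ls\omega\cS$, so elliptic regularity gives
\begin{equation}\label{Bxi}
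|B-\beta_0\xi|_{5/2}\ls\omega\cS .
\end{equation}
Hence $\cS\ls[\xi]_{5/2}+\omega\cS$, and the last term can be absorbed.

Finally, $RD_\beta X$ is tangent to $\Gamma$ and $Rn=N$. By \eqref{traction}, $R\L(X)-\gamma_0^*S-\beta_0^*M$ has tangential part $\mathcal Q_1$ and normal part $\mathcal Q_2$. The operator $\gamma_0^*$ and the tangential part of $\beta_0^*$ have order one, and the normal part of $\beta_0^*$ has order two. So \eqref{Gxi} and \eqref{Bxi} imply \eqref{linearize}.
\end{proof}

\subsection{Rigidity}
The following is a small-strain form of the nonlinear Korn inequality on a surface; compare \cite{CGM}.

\begin{lemma}\label{rigid}
There is a rigid motion $Q$ such that $|QX-x|_1\ls E(X)^{1/2}$.
\end{lemma}
\begin{proof}
Let ${\mathcal F}=g_0^{\alpha\beta}D_\alpha X\otimes D_\beta x+n\otimes N$. By \eqref{GW}, $D{\mathcal F}$ is a linear combination of $\Theta$, $G$ and $B$ with coefficients bounded in $H^{5/4}$. Hence $|D{\mathcal F}|_{-1}\ls|G|_0+|B|_0$. Since $\Gamma$ is connected, ${\mathcal F}$ is within $O(E^{1/2})$ of its mean in $L^2$. Pointwise, it is within $O(|G|)$ of $SO(d)$. It is therefore within $O(E^{1/2})$ of a constant rotation in $L^2$, and Poincar\'e's inequality completes the proof.
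\end{proof}

\section{The regularized problem}
Sections 6--9 prove the following statement. In it, geometric quantities are those of $\eta_0$.

\begin{proposition}\label{exist}
Let $\eta_0$ satisfy $\omega\le\omega_0/8$ and $\cS<\infty$, and let $\div_au_0=0$. Suppose that for some $q_0$ the quantity
\begin{align*}
\cD={}&\|u_0\|_2+\|q_0\|_1+|n\cdot u_0|_2+|w|_3+|B|_{3/2}+\|F\|_*\\
&+\rho^{1/2}|u_0|_2+\rho^{-1/2}|\T(u_0,q_0)N+\L(X)|_0
\end{align*}
is finite. If $\rho=0$, omit the second line and assume instead that $\T(u_0,q_0)N+\L(X)=0$. Then \eqref{lag} has a strong solution on $[0,T]$ with $\omega\le\omega_0/2$ and
\[
\|v\|_{{\mathcal V}^3(T)}+\|q\|_{L^2H^2}+\|\cS\|_{L^2(0,T)}\le M_0 .
\]
The numbers $T\in(0,1]$ and $M_0$ depend only on an upper bound for $\cD$.
\end{proposition}

Until Section \ref{general} we assume that $\rho>0$, that $\eta_0,u_0,q_0,F$ are smooth, and that $\omega(0)\le\omega_0/4$. For $\kappa\in(0,1)$ we damp the shell and replace the accelerations by their Yosida approximations:
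\begin{subequations}\label{reg}
\begin{alignat}{2}
JZ-\div\T(v,q)&=JF,\qquad\div_av=0&\quad&\text{in }\Omega,\label{rega}\\
\rho Y+\kappa L^2v+\T(v,q)N+\L(X)&=0&&\text{on }\Gamma,\label{regb}\\
\eta_t=v,\qquad U_t=Z:=\frac{v-U}\kappa,&\qquad V_t=Y:=\frac{v|_\Gamma-V}\kappa .\label{regc}
\end{alignat}
\end{subequations}
This is an ordinary differential equation for $(\eta,U,V)$ in ${\mathbf B}\times H^1(\Omega)\times H^{5/2}(\Gamma)$, where
\[
{\mathbf B}=\{\eta\in H^3(\Omega):\eta|_\Gamma\in H^{9/2}(\Gamma)\}.
\]
Indeed, for given $(\eta,U,V)$, equations \eqref{rega}--\eqref{regb} are linear in $(v,q)$, and $\L(X)\in H^{1/2}$. The Lax--Milgram lemma gives a unique $v\in H^1(\Omega)$ with $v|_\Gamma\in H^2$ and $\div_av=0$. The right inverse $\B(\cdot,0)$ of $\div_a$ gives a unique $q\in L^2$. Now $\T N\in H^{-1/2}$, so \eqref{regb} gives $v|_\Gamma\in H^{7/2}$. Lemma \ref{stokes} then gives $(v,q)\in H^3\times H^2$, and \eqref{regb} gives $v\in{\mathbf B}$.

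The solution $(v,q)$ depends smoothly on $(t,\eta,U,V)$. It is bounded and Lipschitz on bounded sets on which $\|\eta-x\|_3\le\omega_0$. Thus \eqref{reg} has a solution that is smooth in time, and it continues as long as it stays bounded and $\omega<\omega_0$.

To choose the initial values, define $Z(0)$ and $Y(0)$ by \eqref{rega}--\eqref{regb} with $(\eta,v,q)=(\eta_0,u_0,q_0)$. Put $U(0)=u_0-\kappa Z(0)$ and $V(0)=u_0-\kappa Y(0)$. By uniqueness, $(v,q)(0)=(u_0,q_0)$. We take $\kappa$ so small, depending on $\rho$ and the smooth data, that each initial quantity below carrying a positive power of $\kappa$ is at most $1$. In particular,
\[
\|Z(0)\|_0+\rho^{1/2}|Y(0)|_0+\rho^{1/2}|V(0)|_2+|b_t(0)|_0\ls1+\cD .
\]

\section{A priori estimates for the acceleration}
Let $\xi=\G w$. For $t\le1$, as long as $\omega\le\omega_0$, define
\begin{align*}
\cX(t)^2={}&\sup_{[0,t]}\big(\|Z\|_0^2+\rho|Y|_0^2+|b_t|_0^2+\kappa|\xi|_{9/2}^2\big)\\
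&+\int_0^t\big(\|v_t\|_1^2+\kappa|v_t|_2^2+\|v\|_3^2+\cS^2\big).
\end{align*}
We write $\cP$ for a polynomial in $\cD+\cX(t)$, and $\cR$ for any quantity of the form
\[
\cR=\cP_0(\cD)+C\omega_0\cX(t)^2+(t^{1/8}+\kappa^{1/8})\cP ,
\]
where $\cP_0$ is a polynomial. The constant $C$ and the polynomials have the same dependence as the constants in $\ls$. We shall prove that $\cX^2\le\cR$. Time integrals and suprema are over $[0,t]$.

\subsection{Quantities controlled by $\cX$}
We have $Z+\kappa Z_t=v_t$ in $\Omega$, and $Y+\kappa Y_t=v_t$ and $V+\kappa V_t=v$ on $\Gamma$. Hence
\begin{equation}\label{yosida}
\int\big(\|Z\|_1^2+|Y|_{1/2}^2\big)\ls1+\int\|v_t\|_1^2,\qquad\int|V|_{5/2}^2\le1+\int|v|_{5/2}^2,
\end{equation}
and $\sup|V|_{3/2}\le1+\sup|v|_{3/2}$. Testing \eqref{rega}--\eqref{regb} with $\B(q,0)$, whose trace is a multiple of $x$, gives
\begin{equation}\label{qL2}
\|q\|_0\ls1+\|Z\|_0+\rho|Y|_0+\|v\|_1+\|F\|_0 .
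\end{equation}
Equation \eqref{rega} controls $\nabla q$, and \eqref{regb} controls $\kappa L^2v$, because $|\L(X)|_{1/2}\ls\cS$. Together with the usual trace inequalities in time, this yields
\begin{equation}\label{linearbounds}
\sup\big(\|v\|_2^2+\|q\|_1^2+|B|_{3/2}^2\big)+\int\big(\|q\|_2^2+\kappa^2|v|_{9/2}^2\big)\ls1+\cD^2+\cX^2 .
\end{equation}
We also have $\frac d{dt}|v|_{13/4}^2\le2|v|_{9/2}|v_t|_2$. Since $w=L^{-1}R^TL\xi$, we have $|w|_{9/2}\ls(1+|B|_{3/2})|\xi|_{9/2}$. Therefore
\begin{equation}\label{kbounds}
\sup\big(\kappa^{3/4}|v|_{13/4}+\kappa^{1/2}|w|_{9/2}\big)\le\cP .
\end{equation}
Finally, interpolation gives
\begin{equation}\label{short}
\|v(t)-u_0\|_{7/4}+|\omega(t)-\omega(0)|\le t^{1/8}\cP,\qquad\int\big(|v|_2^2+|V|_2^2\big)\le t^{1/2}\cP .
\end{equation}

\subsection{The time-differentiated estimate}
\begin{lemma}\label{timelemma}
We have
\[
\sup\big(\|Z\|_0^2+\rho|Y|_0^2+|b_t|_0^2\big)+\int\big(\|v_t\|_1^2+\kappa|v_t|_2^2+\|Z\|_1^2+|Y|_{1/2}^2\big)\le\cR .
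\]
\end{lemma}
\begin{proof}
Differentiate \eqref{rega}--\eqref{regb} in time and test with $v_t$. With $E''$ and $E'''$ denoting derivatives of $E$ at $X$, we get
\begin{align*}
&\frac12\frac d{dt}\Big[\int_\Omega J|Z|^2+\rho|Y|_0^2+E''(v,v)\Big]+\frac\nu2\int_\Omega J|\Def_av_t|^2\\
&\qquad\qquad+\kappa\Big[\int_\Omega J|Z_t|^2+\rho|Y_t|_0^2+|v_t|_2^2\Big]\\
&\quad=\frac12E'''(v,v,v)+\Pi+\int_\Omega JF_t\cdot v_t+O\big(\|v\|_2^2\|v_t\|_1\big).
\end{align*}
Since $\tr(\nabla v_t\,a)=-\tr(\nabla v\,a_t)$, the pressure term is
\[
\Pi=-\frac d{dt}\int_\Omega Jq\tr(\nabla v\,a_t)+\int_\Omega Jq\tr(\nabla v\,a_{tt}+2\nabla v_t\,a_t).
\]
The last integral is $O(\|q\|_1\|v\|_2\|v_t\|_1+\|q\|_1\|v\|_2^3)$, so its time integral is at most $t^{1/2}\cP$. The differentiated integral is $O(\|q\|_0\|v\|_{7/4}^2)$. By \eqref{qL2} and \eqref{short}, this is at most $\delta(\|Z\|_0^2+\rho|Y|_0^2)+C_\delta\cR$ for any $\delta>0$.

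The normal is a smooth function of $DX$. The $j$-th variation of $b$ in the direction $v$ is therefore $O(|Dv|^{j-1}(|D^2v|+|D^2X||Dv|))$. Moreover,
\[
\big\||D^2v|+|D^2X||Dv|\big\|_{L^{8/3}}\ls|v|_{9/4},\qquad\|Dv\|_{L^4}\ls|v|_{3/2}.
\]
H\"older's inequality gives
\[
|E'''(v,v,v)|\ls|v|_{9/4}^2|v|_{3/2}\ls|v|_{5/2}^{3/2}|v|_{3/2}^{3/2},
\]
and the time integral of this is at most $t^{1/4}\cP$.

The second variation of $b$ is $2n_t\cdot D^2v+O(|Dv|^2|D^2X|)$, and $|Mn_t|_{1/2}\ls\omega|v|_{3/2}$. Hence
\[
E''(v,v)=\int_\Gamma\big(\bA_mg_t:g_t+\bA_bb_t:b_t\big)+O\big(\omega|v|_{3/2}^2\big).
\]
Now integrate in time. Use Korn's inequality with $\|v_t\|_0\le\|Z\|_0+\kappa\|Z_t\|_0$, absorb the force term by Young's inequality, and apply \eqref{yosida}.
\end{proof}

\section{Estimates on the boundary}
\subsection{Reduction to a linear equation}
Put
\[
\theta=\G v,\quad\bar\theta=\G V,\quad\zeta=\G Y,\quad k=\G_tw,\quad l=\G_tV .
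\]
Then
\begin{equation}\label{kin}
\xi_t=\theta+k,\qquad\bar\theta_t=\zeta+l,\qquad\theta=\bar\theta+\kappa\zeta .
\end{equation}
By \eqref{G}, $|k|_{5/2}\ls\omega|v|_{5/2}$ and $\int|l|_{3/2}^2\le t^{1/2}\cP$. We also have
\begin{equation}\label{lower}
\int\big(|\theta_t|_{1/2}^2+|\zeta|_{1/2}^2+|\theta|_2^2+[\xi]_{3/2}^2+\kappa|\theta|_3^2\big)\le\cR .
\end{equation}
The first three terms are handled by Lemma \ref{timelemma}, \eqref{G} and \eqref{short}. For the fourth, interpolate between $[\xi]_1$ and $[\xi]_{5/2}$. For the fifth, use $\kappa|v|_3^2\le\kappa^{1/2}|v|_{5/2}^{3/2}(\kappa|v|_{9/2})^{1/2}$.

Multiplying \eqref{regb} by $R$ gives
\begin{equation}\label{lin}
\rho\zeta+\kappa L^2\theta+\N\theta+A\xi=f,
\end{equation}
where, with $r$ from \eqref{linearize},
\[
f=\rho(\G-R)Y+\kappa[L,R]Lv+(\N\theta-R\T N)-r .
\]
By \eqref{tame} and \eqref{kbounds},
\[
\kappa|[L,R]Lv|_{3/2}\ls\omega\kappa|v|_{9/2}+\kappa\cS|Lv|_\infty\ls\omega\kappa|v|_{9/2}+\kappa^{1/4}\cP\cS .
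\]
The other terms of $f$ are bounded by \eqref{G}, \eqref{reduce} and \eqref{linearize}. Using Lemma \ref{timelemma} and \eqref{linearbounds}, we obtain
\begin{equation}\label{f}
\int\big(|f_T|_{3/2}^2+|f_N|_{1/2}^2\big)\le\cR .
\end{equation}

\subsection{The tangential velocity}
Subtract $\K^*$ applied to the normal part of \eqref{lin} from its tangential part. By \eqref{schur},
\begin{equation}\label{tang}
\rho\zeta_T+\kappa L^2\theta_T+(\N\theta)_T+\Sigma\xi_T=\kappa\K^*L^2\theta_N+f^\sharp,
\end{equation}
where $f^\sharp=(f+\xi)_T+\K^*(\rho\zeta+\N\theta-f-\xi)_N$. Since $\K^*$ has order $-1$, \eqref{lower} and \eqref{f} give $\int|f^\sharp|_{3/2}^2\le\cR$.

Pair \eqref{tang} with $L^2\theta_T$. By \eqref{kin} and \eqref{DN}, and because $[L,\Sigma]$ has order three,
\begin{align*}
\la\zeta_T,L^2\theta_T\ra&\ge\tfrac12\tfrac d{dt}|\bar\theta_T|_2^2-|l|_{3/2}|\bar\theta|_{5/2},\\
\la\N\theta,L^2\theta_T\ra&\ge c|\theta_T|_{5/2}^2-C|\theta_N|_{5/2}^2-C|\theta|_2^2,\\
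\la\Sigma\xi_T,L^2\theta_T\ra&\ge\tfrac12\tfrac d{dt}\la\Sigma L\xi_T,L\xi_T\ra-C|\xi_T|_{5/2}|\xi_t|_{5/2}-C|\xi_T|_{7/2}|k|_{5/2},\\
\kappa|\la\K^*L^2\theta_N,L^2\theta_T\ra|&\le\kappa|\theta_T|_4^2+C\kappa|\theta|_3^2 .
\end{align*}
The term $\kappa|\theta_T|_4^2$ cancels against the left side of \eqref{tang}. The term $\la f^\sharp,L^2\theta_T\ra$ is treated by Young's inequality. Every remaining error, except the one containing $\theta_N$, has time integral at most $\cR$. Thus
\begin{equation}\label{I}
\rho\sup|\bar\theta_T|_2^2+\sup|\xi_T|_3^2+\int|\theta_T|_{5/2}^2\ls\int|\theta_N|_{5/2}^2+\cR .
\end{equation}

\subsection{The displacement}
Pair \eqref{lin} with $\Lambda^5\xi$ and use \eqref{garding} with $s=5/2$. The terms with $f$, $\N\theta$ and $\zeta_N$ are bounded by
\[
C\big(|f_T|_{3/2}+|f_N|_{1/2}+|\theta|_{5/2}+|\zeta|_{1/2}\big)[\xi]_{5/2}.
\]
For the other two terms, \eqref{kin} gives
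\begin{align*}
\la\zeta_T,\Lambda^5\xi_T\ra&=\tfrac d{dt}\la\bar\theta_T,\Lambda^5\xi_T\ra-\la\bar\theta_T,\Lambda^5(\theta+k)\ra-\la l,\Lambda^5\xi_T\ra,\\
\kappa\la L^2\theta,\Lambda^5\xi\ra&\ge\tfrac\kappa2\tfrac d{dt}|\xi|_{9/2}^2-\kappa|k|_{9/2}|\xi|_{9/2}.
\end{align*}
In the first line we use $|\la\bar\theta_T,\Lambda^5\xi_T\ra|\le|\bar\theta_T|_2|\xi_T|_3$ and \eqref{yosida}. For the second, $Lk=R_tLw$ has the form $\Psi(x,Dw)\,Dv\,Lw$. Hence \eqref{tame} gives
\[
|k|_{9/2}\ls|v|_{7/2}|w|_{13/4}+|v|_{5/2}|w|_{9/2}.
\]
Here $|w|_{13/4}\ls\cS^{3/4}$ and $\kappa|v|_{7/2}^2\le\kappa|v|_{9/2}|v|_{5/2}$. By \eqref{linearbounds} and \eqref{kbounds}, $\int\kappa^{1/2}|k|_{9/2}\le t^{1/8}\cP$. Combining these bounds with \eqref{I}, we find
\begin{equation}\label{II}
\kappa\sup|\xi|_{9/2}^2+\int[\xi]_{5/2}^2\ls\int|\theta_N|_{5/2}^2+\cR .
\end{equation}

\subsection{The normal velocity}
Write $\theta_N=\partial_t\xi_N-k_N$ and integrate by parts in time:
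\[
\int|\theta_N|_{5/2}^2=\la\Lambda^5\theta_N,\xi_N\ra\Big|_0^t-\int\la\Lambda^5\partial_t\theta_N,\xi_N\ra-\int\la\Lambda^5\theta_N,k_N\ra .
\]
We have $|\xi_N|_3\ls\omega_0$ and $|\theta_N|_2=|n\cdot Lv|_0\ls|b_t|_0+|v|_{3/2}$. So the first term on the right is at most $\cR$, and so is the third. The second is at most $\int|\theta_t|_{1/2}[\xi]_{5/2}$. By \eqref{lower},
\begin{equation}\label{III}
\int|\theta_N|_{5/2}^2\le\delta\int[\xi]_{5/2}^2+C_\delta\cR\qquad\text{for every }\delta>0 .
\end{equation}
The parameter $\delta$ is free, so the constant in \eqref{II} need not be small. This is why the thickness plays no role.

\section{Existence}
\subsection{$\kappa$-independent estimates}
Fix $\delta$ in \eqref{III} so small that its first term is absorbed in \eqref{II}. Then \eqref{I} and \eqref{II} give
\[
\kappa\sup|\xi|_{9/2}^2+\int\big(|\theta|_{5/2}^2+[\xi]_{5/2}^2\big)\le\cR .
\]
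By Lemma \ref{good}, \eqref{reduce} and Lemma \ref{timelemma}, $\cX^2\le\cR$. The constant $C$ in $\cR$ does not depend on the data, so we may require $C\omega_0\le\frac12$. It follows that
\[
\cX(t)^2\le\cP_0(\cD)+(t^{1/8}+\kappa^{1/8})\cP .
\]
The function $\cX$ is continuous, and $\cX(0)\ls1+\cD$. A continuity argument, together with \eqref{short}, now gives $T$ and $M$, depending only on an upper bound for $\cD$, such that $\cX\le M$ and $\omega\le\omega_0/2$ up to time $T$ for all small $\kappa$. By \eqref{kbounds} the solution stays bounded in the space of Section 6, so it exists on all of $[0,T]$.

\subsection{The limit $\kappa\to0$}
Along a subsequence, $v$ converges weakly in ${\mathcal V}^3(T)$ and $q$ converges weakly in $L^2H^2$. By compactness, $\eta$ converges strongly in $C([0,T];H^{11/4})$. Thus $a$ converges uniformly, and $X$ converges in $C([0,T];H^{9/4})$. This suffices to pass to the limit in $\T$ and in $\la\L(X),\phi\ra$ for smooth $\phi$. By \eqref{regc}, $U-v\to0$ and $V-v\to0$, so $Z$ and $Y$ converge weakly to $v_t$ and its trace. Also $\kappa L^2v\to0$ in distributions. The bounds pass to the limit by weak lower semicontinuity. This proves Proposition \ref{exist} for $\rho>0$ and smooth data.

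\subsection{General data}\label{general}
The same compactness argument applies to any convergent sequence of data along which $\cD$ is bounded. We construct such sequences.

\emph{The case $\rho>0$.} We first approximate $w=w(0)$ by smooth fields in such a way that $w$ converges in $H^3$ and $b$ converges in $H^2$. Let $w^\delta=(1-\delta^2\Delta_\Gamma)^{-1}w$. Then $w^\delta\to w$ in $H^{7/2}$, and
\[
(1-\delta^2\Delta_\Gamma)(n\cdot D^2w^\delta)=n\cdot D^2w-\delta^2[\Delta_\Gamma,n\cdot D^2]w^\delta .
\]
Since $\cS<\infty$, we have $n\in H^{7/2}$ and $n\cdot D^2w\in H^{5/2}$, and the commutator term $[\Delta_\Gamma,n\cdot D^2]w^\delta$ is bounded in $H^{1/2}$. Therefore $n\cdot D^2w^\delta\to n\cdot D^2w$ in $H^2$. With $X^\delta=x+w^\delta$ and $n^\delta$ its normal,
\[
|(n^\delta-n)\cdot D^2X^\delta|_2\ls|n^\delta-n|_\infty|X^\delta|_4+|n^\delta-n|_2|X^\delta|_{7/2}=O(\delta^{1/2}).
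\]
Hence $b^\delta\to b$ in $H^2$. Each $w^\delta$ can in turn be approximated in $H^4$ by smooth fields, which gives the required sequence. By \eqref{traction}, $\L(X)$ converges in $L^2$ along it.

Extend these boundary values to smooth maps converging to $\eta_0$ in $H^3(\Omega)$. Approximate $q_0$ in $H^1$, $F$ in $\|\cdot\|_*$, and $u_0$ simultaneously in $H^2(\Omega)$ and $H^2(\Gamma)$. From each approximate velocity $u$ subtract the smooth field $\B(\div_au,0)$, formed with the approximate geometry. This correction tends to zero in both norms. Then $\cD$ converges, and the proposition follows for $\rho>0$.

\emph{The case $\rho=0$.} Keep $\eta_0$, $q_0$ and $F$, and put
\[
\psi^\delta=(I-n\otimes n)(e^{-\delta^2L}-1)u_0|_\Gamma,\qquad u_0^\delta=u_0+\B(0,\psi^\delta).
\]
Since $\psi^\delta\cdot n=0$, the constant $c$ of Lemma \ref{stokes} vanishes, and $n\cdot u_0^\delta=n\cdot u_0$ on $\Gamma$. The trace of $u_0^\delta$ is $(I-n\otimes n)e^{-\delta^2L}u_0+(n\cdot u_0)n$, so $|u_0^\delta|_2\ls\delta^{-1/2}\cD$. Lemma \ref{stokes} gives $\|u_0^\delta-u_0\|_2\ls\cD$ and $\|u_0^\delta-u_0\|_1\ls\delta\cD$. The trace inequality then gives $|\nabla(u_0^\delta-u_0)|_0\ls\delta^{1/2}\cD$.

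Consequently the data $u_0^\delta$ with density $\rho=\delta$ have norm at most $C\cD$. Our constants are uniform for bounded $\rho$, so we may let $\delta\to0$. This completes the proof of Proposition \ref{exist}.

To obtain existence in Theorem \ref{local}, take $q_0=0$ if $\rho>0$. If $\rho=0$, take for $q_0$ the harmonic extension of $\nu N\cdot\Def u_0N$.

\section{Uniqueness and necessity}
Let $(\eta,v,q)$ and $(\tilde\eta,\tilde v,\tilde q)$ be strong solutions with forces $F$ and $\tilde F$ and the same $J$. Assume that both satisfy $\omega\le\omega_0$. Set
\[
\begin{gathered}
z=\eta-\tilde\eta,\quad y=z_t,\quad m=n-\tilde n,\quad\hat g=g-\tilde g,\quad e=b-\tilde b,\\
\hat\Theta=\Theta-\tilde\Theta,\quad\mu=n\cdot Dz=-m\cdot D\tilde X,\quad\tilde D^2=D^2-\tilde\Theta^\sigma D_\sigma,\\
\cY=\|y\|_H^2+\|z\|_1^2+|z|_1^2+|e|_0^2,\qquad\cW=\|y\|_1^2+|z|_{3/2}^2+|e|_{1/2}^2 .
\end{gathered}
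\]
We write $K$ for constants that depend on the norms of the two solutions. We write $\ell$ for $K(1+\|v\|_3+\|\tilde v\|_3+\|v_t\|_1+\|\tilde v_t\|_1+\|\tilde q\|_2)$, which is square integrable in time. A term is called \emph{negligible} if, for every $\delta>0$, it is bounded by
\[
\cI=(C\omega_0+\delta)\cW+K_\delta\ell^2\big(\cY+|z|_\infty^2\big)+\ell|z|_{3/2}|m|_\infty+\|F-\tilde F\|_0^2 ,
\]
with $C$ independent of the solutions.

\subsection{Some a priori estimates}
From \eqref{GW} we obtain the identities
\begin{equation}\label{ids}
\hat g=\gamma_Xz-Dz\cdot Dz,\qquad e=n\cdot\tilde D^2z-\tfrac12\tilde b|m|^2,
\end{equation}
and, for $s\in\{0,\frac12\}$, the bounds
\begin{equation}\label{mTheta}
|m|_{s+1}+|\mu|_{s+1}\ls|z|_{s+1}+|e|_s,\qquad|\hat\Theta|_{s-1}\ls|z|_{s+1}.
\end{equation}
For any $\phi$,
\[
n\cdot\tilde D^2\phi-\beta_0R\phi=-\tilde\Theta^\sigma\big(D_\sigma(R\phi)_N-D_\sigma n\cdot\phi\big)-N\cdot[D^2,R]\phi .
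\]
Since $|R-I|_{9/4}+|\tilde\Theta|_{1/2}\ls\omega_0$ and $|R|_{5/2}\le K$, the product rules give
\begin{equation}\label{compare}
|\gamma_X\phi-\gamma_0R\phi|_s+|n\cdot\tilde D^2\phi-\beta_0R\phi|_s\ls
\begin{cases}\omega_0[R\phi]_s,&s=-\frac12,\,0,\\ \omega_0[R\phi]_s+K|\phi|_{5/4},&s=\frac12 .\end{cases}
\end{equation}
By \eqref{ids}, the bounds \eqref{compare} with $\phi=z$ and $s=0,\frac12$ also hold with $\hat g$ and $e$ in place of $\gamma_Xz$ and $n\cdot\tilde D^2z$. Consequently $[Rz]_{1/2}$ and $|z|_{3/2}+|e|_{1/2}$ are comparable up to $K|z|_{5/4}$. Moreover, \eqref{korn} gives
\begin{equation}\label{korn2}
|z|_1\ls|\hat g|_0+|e|_0+|z|_0 .
\end{equation}

Subtract the two systems and test with $\phi\in H^1(\Omega)$ such that $\div_a\phi=0$. This gives
\begin{equation}\label{diff}
\begin{aligned}
(y_t,\phi)_H+\frac\nu2\int_\Omega J\Def_ay:\Def_a\phi&+\sum_{j=1}^5I_j\\
&=\int_\Omega J(F-\tilde F)\cdot\phi+O\big(\ell\|z\|_1\|\phi\|_1\big),
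\end{aligned}
\end{equation}
where
\[
\begin{gathered}
I_1=\la\bA_m\hat g,\gamma_X\phi\ra,\quad I_2=\la\bA_be,n\cdot\tilde D^2\phi\ra,\quad I_3=2\la\tilde S,Dz\cdot D\phi\ra,\\
I_4=\la\tilde M,m\cdot\tilde D^2\phi\ra,\quad I_5=-\la M:\hat\Theta^\sigma,n\cdot D_\sigma\phi\ra .
\end{gathered}
\]
By \eqref{tame}, $|\tilde Mm|_{3/2}\ls\omega_0|m|_{3/2}+K|m|_{5/4}$. Hence
\begin{equation}\label{I34}
|I_3|+|I_4|\ls\big(\omega_0\cW^{1/2}+K|m|_{5/4}\big)|\phi|_{1/2}.
\end{equation}
Norms of intermediate order, such as $|m|_{5/4}$, $|z|_{5/4}$ and $\|y\|_{3/4}$, are bounded by $\delta\cW^{1/2}+C_\delta\cY^{1/2}$. A boundary value $cx$ contributes $O(|c|\cY^{1/2})$ to $\sum I_j$. This is negligible for both test functions below, so we omit it.

\subsection{The energy of the difference}
Take $\phi=y+\phi_1$, where
\[
\phi_1=\B(f,\psi),\qquad f=-\div_ay=\tr\big(\nabla\tilde v\,(a-\tilde a)\big),\qquad\psi=(n_t\cdot z)n .
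\]
The term $\psi$ compensates for the rotation of the normal. Lemma \ref{stokes}, \eqref{basic} and \eqref{mult} give
\[
\begin{gathered}
\|\phi_1\|_1\ls\|f\|_0+|\psi|_{1/2}\le\ell\|z\|_1,\qquad\|\phi_1\|_H\le K\|z\|_1,\\
\|f_t\|_{L^1}\le K\|y\|_1+\ell\|z\|_1,\qquad|\psi_t|_{-1/2}\le\ell(|z|_1+|z|_\infty)+K|y|_0 .
\end{gathered}
\]
In the last bound we used $|n_{tt}|_{-1/2}\le\ell$. By \eqref{dual} and \eqref{Bt},
\[
|(y,\partial_t\phi_1)_H|\ls\|y\|_{3/4}\|f_t\|_{L^1}+\|y\|_1|\psi_t|_{-1/2}+\ell^2\cY,
\]
which is negligible. So are the viscous term containing $\phi_1$, the right side of \eqref{diff}, and $I_3+I_4$.

Since $\gamma_X(y+\psi)=\hat g_t+O(|Dz||D\tilde v|+|n_t||z|)$, we have
\[
I_1=\tfrac12\tfrac d{dt}\la\bA_m\hat g,\hat g\ra+O(\ell\cY).
\]
Differentiating the second identity in \eqref{ids} gives, with the product of gradients symmetrized,
\begin{align*}
n\cdot\tilde D^2(y+\psi)-e_t={}&2Dn_t\cdot Dz+\tilde D^2n_t\cdot z-(n_t\cdot z)Dn\cdot Dn\\
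&+\tilde\Theta^\sigma_t\mu_\sigma+\tfrac12\tilde b_t|m|^2+\tilde b\,m\cdot m_t .
\end{align*}
The term $n_t\cdot D^2z$ has cancelled. By \eqref{basic} and \eqref{mult}, the right side is bounded in $H^{-1/2}$ by $\ell(|z|_1+|z|_\infty)$. Thus $I_2-\frac12\frac d{dt}\la\bA_be,e\ra$ is negligible.

Finally, $n\cdot D(y+\psi)=\mu_t+Dn_t\cdot z$, so that
\[
I_5=-\tfrac d{dt}\la M:\hat\Theta,\mu\ra+\la M_t:\hat\Theta,\mu\ra+\la M:\hat\Theta_t,\mu\ra-\la M:\hat\Theta,Dn_t\cdot z\ra .
\]
By \eqref{mult} and \eqref{mTheta}, the second and fourth terms are at most
\[
\ell|z|_{3/2}\big(\cY^{1/2}+|m|_\infty+|z|_\infty\big).
\]
We have $|\hat g_t|_{-1/2}\ls|y|_{1/2}+\ell|z|_1$. The formula for $\Theta$ in \eqref{GW} then gives the same bound for $|\hat\Theta_t|_{-3/2}$. Since $|M\mu|_{3/2}\ls\omega_0|\mu|_{3/2}+K|\mu|_{5/4}$, the third term is negligible as well.

We have shown that
\begin{equation}\label{Phi}
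\Big|\frac{d\Phi}{dt}+\frac\nu2\int_\Omega J|\Def_ay|^2\Big|\le\cI,
\end{equation}
where
\[
\Phi=\tfrac12\big(\|y\|_H^2+\la\bA_m\hat g,\hat g\ra+\la\bA_be,e\ra\big)+(y,\phi_1)_H-\la M:\hat\Theta,\mu\ra .
\]
The last term of $\Phi$ is $O(|\hat\Theta|_{-1}|M\mu|_1)=O(\omega_0\cY)$. By \eqref{korn2},
\begin{equation}\label{PhiY}
c\cY-K\|z\|_1^2\le\Phi\le C\cY+K\|z\|_1^2 .
\end{equation}

\subsection{A gain of half a derivative}
Now let $\chi=Rz$ and take $\phi=\phi_2=\B(0,\psi)$ with $\psi=R^T\Lambda\chi$. By \eqref{compare} with $s=\pm\frac12$,
\[
I_1+I_2=\la A\chi,\Lambda\chi\ra+O\big(\omega_0[\chi]_{1/2}^2+K|z|_{5/4}[\chi]_{1/2}\big).
\]
The terms $I_3$ and $I_4$ are negligible by \eqref{I34}. So is $I_5$, because
\[
|I_5|\ls\omega_0|\hat\Theta|_{-1/2}|n\cdot D\psi|_{1/2}\ls\omega_0|z|_{3/2}[\chi]_{1/2}.
\]
In addition,
\[
\|\phi_2\|_1\ls|z|_{3/2},\qquad\|\phi_2\|_H\ls|z|_1,\qquad|\psi_t|_{-1/2}\ls|y|_{1/2}+\ell|z|_{1/2}.
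\]
Using \eqref{garding}, \eqref{dual} and \eqref{Bt}, we conclude that
\begin{equation}\label{half}
\tfrac d{dt}(y,\phi_2)_H+c\big(|z|_{3/2}^2+|e|_{1/2}^2\big)\le C\|y\|_1^2+\cI,\qquad|(y,\phi_2)_H|\le C\cY .
\end{equation}
The constants $c$ and $C$ do not depend on the solutions.

\subsection{Proof of uniqueness}\label{unique}
Suppose that $F=\tilde F$ and $\cY(t_0)=0$. Add a small fixed multiple of \eqref{half} to \eqref{Phi}, and use Korn's inequality for $y$. The term $K\|z\|_1^2$ in \eqref{PhiY} is harmless, since its time derivative is negligible. For $\omega_0$ and $\delta$ small we obtain
\[
\cY(t)\le K\int_{t_0}^t\ell^2\big(\cY+|z|_\infty^2+|m|_\infty^2\big).
\]
Since $|z|_2+|m|_2\le K$, the inequality of Brezis and Gallouet \cite{BG} and \eqref{mTheta} give
\[
|z|_\infty^2+|m|_\infty^2\le K\cY\log(2+1/\cY).
\]
Osgood's lemma \cite{BCD} shows that $\cY=0$. The pressures then agree by \eqref{lag}.

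The solution of Proposition \ref{exist} has $\omega\le\omega_0/2$, and $\omega$ is continuous along every strong solution. A second solution that agrees with it up to time $t_0$ therefore has $\omega\le\omega_0$ a little longer, and so continues to agree with it. This proves the uniqueness in Theorem \ref{local}.

\subsection{Necessity of \eqref{H}}
Let a strong solution with $\eta_0=x$ be given. Shorten its time interval so that $\omega\le\omega_0$. For small $h>0$, apply \eqref{Phi} with $\tilde\eta(t)=\eta(t+h)$. The regularity of a strong solution gives, with $K$ independent of $h$,
\[
\sup\big(\|z\|_1^2+|z|_{3/2}^2\big)+\int\big(\cW+|m|_\infty^2+\|F-\tilde F\|_0^2\big)\le Kh^2 .
\]
In particular, $\cY(t_1)\le Kh^2$ for some $t_1$. By \eqref{Phi} and \eqref{PhiY},
\[
\cY(t)\le Kh^2+K\int_t^{t_1}\ell^2\cY\qquad(t\le t_1).
\]
Gronwall's inequality, applied backward in time, gives $|b(h)-b_0|_0\le Kh$. Now $(b(h)-b_0)/h\to\beta_0u_0$ in $H^{-1/2}$. Hence $\beta_0u_0\in L^2$, and so $u_0\cdot N\in H^2(\Gamma)$.

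If $\rho=0$, take the tangential part of \eqref{bc} after multiplying by $R$. The pressure drops out. By \eqref{traction}, the remaining terms are continuous in time with values in $L^2(\Gamma)$. At $t=0$ we get $(\Def u_0\,N)_T=0$.

If $\rho>0$, then \eqref{bc} and \eqref{linearize} give $(Rv_t)_T\in L^2H^{3/2}$. By \eqref{G}, $(\G v)_T\in L^2H^{5/2}\cap H^1H^{3/2}$, and this space embeds in $C([0,T];H^2)$. At $t=0$ we get $(u_0)_T\in H^2(\Gamma)$. The proof of Theorem \ref{local} is complete.

\section{Global existence and decay}
We prove Theorem \ref{global}. Testing \eqref{lag} with $v$ gives
\begin{equation}\label{energy}
\frac{d\cE}{dt}=-\frac\nu2\int_\Omega J|\Def_av|^2 .
\end{equation}
The problem and the class of strong solutions are invariant under rigid motions. They are also invariant under relabeling of the fluid by an $H^3$ diffeomorphism of $\overline\Omega$ that fixes $\Gamma$ pointwise.

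\subsection{Restarting the solution}
Let $T_0$ and $M_0$ be given by Proposition \ref{exist} for $\cD\le1$. Call a time \emph{good} if, after a rigid motion and a relabeling, the state at that time satisfies the hypotheses of that proposition with $\cD\le1$, and also $|w|_1\ls\cE^{1/2}$. The time $t_0=0$ is good when $\epsilon_*$ is small.

Let $t_j$ be good, and solve on $[t_j,t_j+T_0]$. There is a time $t_{j+1}\in[t_j+T_0/2,t_j+T_0]$ at which \eqref{bc} holds and
\[
\|v\|_3+\|q\|_2+\cS\le M_1,
\]
where $M_1$ depends only on $M_0$ and $T_0$. We claim that $t_{j+1}$ is good.

Apply the rigid motion of Lemma \ref{rigid}. The new displacement is bounded in $H^{7/2}$ and is $O(\cE^{1/2})$ in $H^1$. By interpolation and \eqref{energy},
\[
|w|_3+|B|_2\le C\cE(0)^{1/10}.
\]
Relabel the fluid so that $\eta-x$ becomes the harmonic extension of $w$. Then $\omega$ is small, and so is $|\L(X)|_0$ by \eqref{traction}. The new velocity is bounded in $H^3$ and is $O(\cE(0)^{1/2})$ in $L^2$. It is therefore small in $H^{11/4}(\Omega)$, and its trace is small in $H^2(\Gamma)$.

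If $\rho>0$, take $q_0=0$. If $\rho=0$, the trace of $q$ is bounded in $H^{3/2}$, and by \eqref{bc} it is small in $L^2$. Take for $q_0$ its harmonic extension, which is small in $H^1$. In both cases $\cD\le1$ and $\omega\le\omega_0/8$, provided that $\epsilon_*$ is small. The required smallness does not depend on $j$. This proves the claim.

Since $t_{j+1}-t_j\ge T_0/2$, the solution is global. Section \ref{unique}, applied on each step, shows that it is unique. On each step $\|v\|_2+|w|_3\le C$ in the normalized variables. Interpolation with the energy and Lemma \ref{rigid} gives \eqref{stab}.

\subsection{Exponential decay}
Let $r$ be an infinitesimal rigid motion. Testing with $r\circ\eta$ shows that $(v,r\circ\eta)_H$ is conserved. Assume that all these quantities vanish, and work on $I=[t_j,t_{j+1}]$ in the normalized variables. Since $\omega\le\omega_0$, Korn's inequality gives $\|v\|_1\ls\|\Def_av\|_0$. With $\cE_j=\cE(t_j)$ and $d_j=\cE_j-\cE_{j+1}$, it follows from \eqref{energy} that $\int_I\|v\|_1^2\ls d_j$. Hence $|w|_0^2\ls\cE_j$ on $I$. By \eqref{korn2} with $\tilde X=x$, also $|w|_1^2\ls\cE_j$ on $I$.

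Let $\phi=\B(0,w)$, with trace $w+cx$. The surfaces $X$ and $x$ enclose the same volume. Taylor expansion of the volume at $X$ gives $\la w,Ja^TN\ra=O(|w|_1^2)$, and hence $|c|\ls\omega_0|w|_1$. Furthermore,
\[
\gamma_Xw=G+Dw\cdot Dw,\qquad\beta_Xw=B+\tfrac12|n-N|^2b_0-\Theta^\sigma n\cdot D_\sigma w .
\]
By \eqref{mTheta} with $\tilde X=x$, we obtain $\la\L(X),\phi\ra\ge2E(X)-C\omega_0\cE_j$. We may assume that $C\omega_0\le1$.

Choose a cutoff $0\le\vartheta\in C_c^\infty(I)$ with integral one and with $C^1$ norm bounded in terms of $T_0$. Test \eqref{lag} with $\vartheta\phi$ and integrate by parts in time. We have $\|\phi\|_1\ls\cE_j^{1/2}$ and, by \eqref{Bt},
\[
\|\phi_t\|_H\ls\|v\|_1+\|v\|_3\cE_j^{1/2}.
\]
Thus the inertial and viscous terms are at most $C'(d_j\cE_j)^{1/2}$, where $C'$ depends on $M_0$ and $T_0$ but not on $j$. The same bound holds for $\int_I\vartheta\|v\|_H^2$. Therefore
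\[
\cE_j-d_j=\cE_{j+1}\le\int_I\vartheta\,\cE\le\tfrac12\cE_j+C'(d_j\cE_j)^{1/2}.
\]
This forces $d_j\ge c\,\cE_j$ with $c>0$ independent of $j$. Since $t_{j+1}-t_j\le T_0$, the energy decays exponentially.

By \eqref{stab}, $X_t$ decays exponentially in $H^{1/2}(\Gamma)$. So $X(t)$ converges exponentially in that space, and by \eqref{stab} the limit is a rigid motion. Since $X(t)$ is bounded in $H^3(\Gamma)$, the convergence is also exponential in $H^{5/2}(\Gamma)$. This completes the proof of Theorem \ref{global}.

\end{document}
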